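# Random Words, Lee–Yang Zeros and Heisenberg Magnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that the nearest-neighbor Heisenberg and XY models, classical or quantum, have no latent heat at any temperature in any dimension, and that all their ergodic phases are magnetized equally strongly. For the classical models, the quantum antiferromagnet and the quantum XY model in three or more dimensions, it follows that the spontaneous magnetization is continuous in the temperature.

## 1. Introduction

An old question about a magnet is whether its order appears gradually or with a jump. For quantum spins this is a question about random words. Give each site of $\mathbb Z^d$ a set of $r$ *slots*, each holding one of two letters. The words on a finite set of sites form a basis of a tensor product of copies of $\mathbb C^2$. We write $X_i,Y_i,Z_i$ for the Pauli matrices at slot $i$, and $X_x,Y_x,Z_x$ for their sums over the slots at site $x$. Let $\Pi$ be the projection that symmetrizes the slots at every site. Its range describes spins of size $r/2$.

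Fix $\Delta\in[-1,1]$ and $0<\beta<\infty$. For distinct slots $i$ at $x$ and $j$ at $y$ put
$$B_{ij}=X_iX_j+\Delta^{|x-y|}Y_iY_j+Z_iZ_j ,$$
where $|x-y|$ is the graph distance and $0^0=1$. For $x\ne y$ let $B_{xy}$ be the sum of these $r^2$ operators. On a cube $\Lambda$ of even side, with periodic boundary conditions, the Gibbs state is
$$\rho=\frac{\Pi e^{\beta K}}{\operatorname{tr}\Pi e^{\beta K}},\qquad K=\sum_{\text{edges }xy}B_{xy}.$$
The case $\Delta=1$ is the Heisenberg *ferromagnet* and $\Delta=0$ is the *XY model*. The case $\Delta=-1$ is the Heisenberg *antiferromagnet*, with its odd spins rotated by $\pi$ about the $Y$ axis. The diagonal of $\rho$ is the law of a random word with dependent letters.

Let $\Gamma$ be the even sublattice if $\Delta=-1$, and $\mathbb Z^d$ otherwise. Put $N=|\Lambda\cap\Gamma|$. An *equilibrium state* is a $\Gamma$-invariant state of the infinite system that minimizes the free energy density, and $\mathcal K$ is the set of these. The quantity we study is the *spontaneous magnetization*
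$$m=m(\beta)=\max_{\omega\in\mathcal K}\omega(Z_0),$$
which is the right derivative of the pressure at zero field.

To state the results, first let $\Delta=\pm1$. By Schur–Weyl duality the space of words on $\Lambda\cap\Gamma$ splits according to partitions $\lambda=(\lambda_1,\lambda_2)$ of $rN$. Each state therefore gives a law to the *shape* $\lambda$, and $\lambda_1-\lambda_2$ is twice the total spin. For all $d$, $r$ and $\beta$ we prove that
$$\frac{\lambda_1-\lambda_2}{N}\to m(\beta)\quad\text{in probability, under every }\omega\in\mathcal K. \tag{1.1}$$
Thus an ordered phase never coexists with a disordered or less ordered one. We also prove that
$$\omega(B_{xy})\ \text{ is the same for all }\omega\in\mathcal K. \tag{1.2}$$
In particular the pressure is continuously differentiable in $\beta$, so there is no latent heat. For the antiferromagnet in $d\ge3$ we deduce that
$$m(\beta)\text{ is continuous},\qquad \lim_{\Lambda}\rho\bigg(\Big(\frac1{|\Lambda|}\sum_{x\in\Lambda}Z_x\Big)^2\bigg)=\frac{m(\beta)^2}{3}. \tag{1.3}$$
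Here $m$ vanishes for small $\beta$ and is positive for large $\beta$ [7, 13], so the Néel transition is continuous.

Section 5 gives the same results for $|\Delta|<1$ and for the classical XY and Heisenberg models. There (1.1) says that every ergodic equilibrium state has magnetization of length $m$, and the 3 in (1.3) becomes 2 for planar spins. For quantum spins (1.3) is proved only when $\Delta\le0$, because it uses an infrared bound. We do not prove that the higher correlations of two ergodic phases agree up to a rotation.

These results extend to continuous symmetry what is known for the Ising model. Bodineau [5] and Raoufi [21] determined its translation-invariant states, and Aizenman, Duminil-Copin and Sidoravicius [1] proved that its transition is continuous. For the classical XY model the phases were known outside a countable set of temperatures [9], which might have included the critical one. Those proofs use correlation inequalities, and ours uses none. Symmetry alone cannot decide the question, since nonlinear $O(n)$ interactions can have first-order transitions [8].

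Koma and Tasaki [14] proved the inequality $\le$ in (1.3), and equality has long been expected. Recent preprints [19, 20] prove that the quantum ferromagnet orders, and obtain its magnetization law on three-dimensional tori at low temperature. As far as we know, (1.1)–(1.3) at arbitrary temperature were open.

Our upper bound on the shape adapts the analysis of words with independent letters by Its, Tracy and Widom [12]. They write the law of the shape as a Schur function of the letter weights times a factor free of those weights, and keep the dominant terms of the determinant for the Schur function. This factorization survives any rotation-invariant interaction. (See [15] for its quantum interpretation and [3] for the complete graph.) It shows that unequal letter weights select the phase with the longest first row. A weak long-range coupling of the wrong sign selects the shortest. If these differed, the competition would produce a singularity at positive field.

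The Lee–Yang theorem [16, 2, 22, 6] forbids such singularities, but it does not allow couplings of the wrong sign. The new step is to imitate those couplings by sparse random defects that it does allow. Related ideas are Newman's rigidity theorem for Gaussian damping [23] and Ruelle's description of the Lee–Yang polynomials [24]. Our last step, from the structure of the phases to continuity, follows the strategy of [1].

## 2. Random Words

Until Section 5 we take $\Delta=\pm1$, except that Sections 2.1, 2.3 and 3 hold for all $\Delta\in[-1,1]$.

### 2.1 Equilibrium States

Let $G$ be a local self-adjoint operator commuting with $\Pi$. Write $G_x$ for its translate by $x$, and $\Sigma G=\sum_{x\in\Lambda\cap\Gamma}G_x$. In this subsection we work on the range of $\Pi$. Set
$$P(G)=\lim_\Lambda\frac1N\log\frac{\operatorname{tr}e^{\beta K+\Sigma G}}{\operatorname{tr}e^{\beta K}},\qquad S(G)=\max_{\omega\in\mathcal K}\omega(G).$$

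We use the following standard facts [11], where $D$ denotes relative entropy.

- The set $\mathcal K$ is a compact face of the set of invariant states, and it contains the limit points of $\rho$.
- Limits of equilibrium states at $\beta_n\to\beta$ are equilibrium states at $\beta$.
- Every $\omega\in\mathcal K$ satisfies $D(\omega|_\Lambda\,\|\,\rho)=o(N)$.
- As $t\downarrow0$, $P(tG)/t\to S(G)$.

For $\Delta=-1$, Gaussian domination [7] gives $P(t(Z_0-Z_e))\le \mathrm{const}\cdot t^2$ for a neighbor $e$ of $0$ and all real $t$. So in every case
$$\omega(Z_x)=\omega(Z_0)\qquad(x\in\mathbb Z^d,\ \omega\in\mathcal K). \tag{2.1}$$

We also need the usual short-time estimate. Let $U$ be the ordered exponential of a generator $\sum_E\Phi_E(s)$, where $\Phi_E$ acts on a set $E$ of at most three sites. Put $\theta=\int\max_x\sum_{E\ni x}\|\Phi_E(s)\|\,ds$. If $A$ acts on $k$ sites, the $n$th term in the commutator series for $UAU^{-1}$ has norm at most $k(k+2)\cdots(k+2n-2)(2\theta)^n\|A\|/n!$. Hence
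$$\|UAU^{-1}-A\|\le\big((1-4\theta)^{-k/2}-1\big)\|A\|\qquad(\theta<1/4). \tag{2.2}$$

To first order it makes no difference whether a perturbation is put into the Hamiltonian or applied as a weight. Precisely,
$$\frac1{tN}\log\rho(e^{t\Sigma G})\longrightarrow S(G) \tag{2.3}$$
when we take the upper or lower limit in $\Lambda$ and then let $t\downarrow0$.

The lower bound is the Golden–Thompson inequality. For the upper bound let $\sigma$ be the state proportional to $e^{t\Sigma G/2}\rho\, e^{t\Sigma G/2}$. Convexity in $t$ gives $\log\rho(e^{t\Sigma G})\le t\sigma(\Sigma G)$. Fix $s>0$ so small that (2.2) applies to $e^{-s\beta K}$ and $s<1/2$. Then $V=\rho^{-s}e^{t\Sigma G/2}\rho^s$ has norm at most $e^{O(tN)}$. Define $\alpha$ by $1/\alpha=1-2s$. Relative entropy is at most the sandwiched Rényi divergence of order $\alpha>1$ [18], so
$$D(\sigma\|\rho)\le\frac1{2s}\log\|\rho^{-s}\sigma\rho^{-s}\|_\alpha=\frac1{2s}\log\frac{\|V\rho^{1/\alpha}V^*\|_\alpha}{\rho(e^{t\Sigma G})}\le O(tN).$$
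The Gibbs variational inequality now gives $\limsup_\Lambda\sigma(\Sigma G)/N\le O(t/u)+P(uG)/u$ for every $u>0$. Taking $u=\sqrt t$ proves (2.3).

### 2.2 Probability Measure on Shapes

A *rotation* acts by $U\in SU(2)$ on the slots in $\Gamma$, and by $\bar U$ on any remaining slots. Rotations preserve $\rho$, $\mathcal K$ and every $B_{xy}$.

Put $\ell=\lambda_1-\lambda_2$ and $M=\Sigma Z_0$. Giving the two letters the weights $p_1=e^h$ and $p_2=e^{-h}$ multiplies the weight of a word by $e^{hM}$. By Schur's lemma, the average of this operator over rotations is the following function of the shape:
$$\frac{s_\lambda(p_1,p_2)}{s_\lambda(1,1)}=\frac{p_1^{\lambda_1+1}p_2^{\lambda_2}-p_2^{\lambda_1+1}p_1^{\lambda_2}}{(\ell+1)(p_1-p_2)}=\frac{\sinh((\ell+1)h)}{(\ell+1)\sinh h}. \tag{2.4}$$
For $\beta=0$ and $r=1$, the law of $\lambda$ weighted by (2.4) and normalized is the measure of [12].

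When $h>0$ the first term of the determinant dominates, and (2.4) is at least $e^{h\ell}/(rN+1)$. Therefore $\rho(e^{h\ell})\le(rN+1)\rho(e^{hM})$. Given $\varepsilon>0$, choose $h$ small in (2.3) and apply Markov's inequality. This gives a $c>0$ such that, for large $\Lambda$,
$$\rho\big(\ell\ge(m+\varepsilon)N\big)\le e^{-cN}. \tag{2.5}$$
If this event has probability $a$ under $\omega\in\mathcal K$, then monotonicity of relative entropy gives $acN-\log2\le D(\omega|_\Lambda\|\rho)=o(N)$. Hence
$$\omega\big(\ell\ge(m+\varepsilon)N\big)\to0. \tag{2.6}$$

This is half of (1.1). For the other half we shall use the fact that the shape can be read from pair interactions. Since $(\Sigma X_0)^2+(\Sigma Y_0)^2+(\Sigma Z_0)^2=\ell(\ell+2)$,
$$R_\Lambda:=\frac1{N^2}\sum_{x\ne y\in\Lambda\cap\Gamma}B_{xy}=\Big(\frac\ell N\Big)^2+O\Big(\frac1N\Big). \tag{2.7}$$

### 2.3 Lee–Yang Operators

Call the letters $0$ and $1$, with $Z=1$ on the first. The *symbol* of an operator $T$ is
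$$\sum_{v,w}T_{vw}\prod_i a_i^{v_i}b_i^{w_i},$$
summed over pairs of words. We call $T$ *Lee–Yang* if it is zero or its symbol has no zero when all $|a_i|,|b_i|<1$. This class contains the identity. It is closed under tensor products and, by Hurwitz's theorem, under limits.

Asano's contraction [2] says that if $c_0+c_1a+c_2b+c_3ab$ has no zero in the bidisc, then $c_0+c_3\zeta$ has none in the disc. Contract every summed index in a product or a trace, and let $\zeta\uparrow1$. This shows that products of Lee–Yang operators are Lee–Yang. It also gives the following.

**(LY)** *Let $T_1,\dots,T_k$ be nonzero Lee–Yang operators that depend analytically on a parameter in a domain. Then $\operatorname{tr}T_1\cdots T_k$ either has no zeros or vanishes identically.*

The examples we need come from a tube domain of the kind used in [17]. Divide the symbols of $X,Y,Z$ by the symbol $1+ab$ of the identity, to get
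$$\mathsf x=\frac{a+b}{1+ab},\qquad \mathsf y=\frac{i(a-b)}{1+ab},\qquad \mathsf z=\frac{1-ab}{1+ab}.$$
Then $\mathsf x^2+\mathsf y^2+\mathsf z^2=1$, and
$$|1+ab|^2\operatorname{Re}\mathsf z=1-|ab|^2,\qquad |1+ab|^2(\operatorname{Im}\mathsf y+i\operatorname{Im}\mathsf x)=(1-|b|^2)a-(1-|a|^2)\bar b.$$
The last expression has modulus at most $(|a|+|b|)(1-|ab|)<1-|ab|^2$. Hence $\operatorname{Re}\mathsf z>|\operatorname{Im}(\mathsf x,\mathsf y)|$.

Take numbers $c_i>0$, real unit vectors $n_i$, a number $\tau\ge0$ and a complex $w$ with $|\operatorname{Im}w|\le\tau$. Consider
$$\sum_i c_i^2+\tau^2+w^2+2\sum_{i<j}c_ic_j\big(X_iX_j+(n_i\cdot n_j)Y_iY_j+Z_iZ_j\big)+2\tau\sum_ic_iZ_i. \tag{2.8}$$
Its symbol, divided by that of the identity, is $\xi_0^2+\xi\cdot\xi$, where
$$\xi_0=\tau+\sum c_i\mathsf z_i,\qquad \xi=\Big(\sum c_i\mathsf x_i,\ \sum c_i\mathsf y_in_i,\ w\Big).$$
The triangle inequality gives $\operatorname{Re}\xi_0>|\operatorname{Im}\xi|$. If the imaginary part of $\xi_0^2+\xi\cdot\xi$ vanishes, then $|\operatorname{Im}\xi_0|\le|\operatorname{Re}\xi|$, and so its real part is positive. Thus *the operator (2.8) is Lee–Yang.*

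The kernel $\Delta^{|x-y|}$ is positive semidefinite, being a product of one-dimensional kernels of this form. So the $n_i$ can be chosen to make the pair terms in (2.8) equal to the $B_{ij}$.

Taking powers of (2.8) on two slots shows that $\exp(c(XX+\delta YY+ZZ))$ is Lee–Yang for $c\ge0$ and $|\delta|\le1$. By the Trotter formula, so is the exponential of any sum of such terms. This is the theorem of [2, 22]. The projection $\Pi$ is Lee–Yang, since it is the limit as $c\to\infty$ of $\exp(c\sum(B_{ij}-1))$, summed over pairs of slots at a common site. Finally, $1+\kappa Z_x$ is Lee–Yang when $\operatorname{Re}\kappa>0$, because $1/\kappa+\sum\mathsf z_i$ has positive real part.

## 3. Sparse Defects

### 3.1 Couplings of the Wrong Sign

Fix a small constant $c_*\le\beta$, its smallness depending only on $d$ and $r$. A *defect* is a triple $(c,A,L)$ with these properties:

1. $0<c\le c_*$, and $A$ is either $0$ or one of the terms $B_{ij}$ of $K$.
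2. $L$ is self-adjoint, acts on at most three sites, and has $\|L\|\le4c$.
3. $e^L$ is Lee–Yang.

A defect will switch off the coupling $A$ for a time $c$ and insert $e^L$. Its *value* is $F=L-cA$, and its *cost* is $\|F\|^2+c^3$.

Call a local operator $G$ *admissible* if for every $\varepsilon>0$ there are finitely many defects and weights $q_k\ge0$ with
$$\Big\|G-\sum_kq_kF_k\Big\|+\sum_kq_k\,\mathrm{cost}_k\le\varepsilon. \tag{3.1}$$
The admissible operators form a convex cone.

Use a single defect with $A=0$, weight $1/c$ and $c\to0$. This shows that real constants are admissible, and that so are the couplings $XX+\delta YY+ZZ$ with $|\delta|\le1$. Taking $L=0$ instead shows that $-A$ is admissible for every term $A$ of $K$. Then $A^2$ is admissible too, because
$$A^2=2+\Delta^2-2A+2(1-\Delta)(XX-YY+ZZ).$$

We now increase the range of the negative couplings by induction. Let $i,i',j$ be slots at sites $x,x',y$, where $x\ne y$, the site $x'$ is a neighbor of $x$, and $|x'-y|=|x-y|+1$. Put
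$$A=B_{ii'},\qquad B=B_{ij},\qquad B'=B_{i'j},$$
and suppose that $-B$ is admissible. Distinct Pauli matrices at $i$ anticommute, so $AB+BA=2B'$.

Apply (2.8) with $\tau=w=0$ and with the weights $1,\ c/2,\ c\eta/2$ on $i,i',j$. It shows that
$$T=1+c(A+\eta B)+\frac{c^2}4(1+\eta^2+2\eta B')$$
is Lee–Yang. Take $c=\eta^2$ with $\eta$ small. Then $(c,A,\log T)$ is a defect. Expanding the logarithm to second order, we find that its value is
$$F=\eta^3B+\frac{\eta^4}4-\frac{\eta^4}2A^2-\frac{\eta^5}2B'+O(\eta^6),$$
and that its cost is $O(\eta^6)$.

Give this defect the weight $2\eta^{-5}$, and add the admissible operator $-2\eta^{-2}B+\eta^{-1}(A^2-\frac12)$. We obtain (3.1) for $G=-B'$ with $\varepsilon=O(\eta)$. So $-B'$ is admissible, and by induction
$$-B_{xy}\ \text{ is admissible for all }x\ne y. \tag{3.2}$$

### 3.2 Replacing a Perturbation by Defects

Let $G$ be a sum of one-site and two-site self-adjoint operators commuting with $\Pi$. Fix defects satisfying (3.1) for some $\varepsilon$, and let $t>0$ be small. The constants in $O(t)$ and $O(t^2)$ below may depend on these choices, but not on $\Lambda$. All other constants depend only on $d$ and $r$.

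Let $\mathcal D$ be a set of translates of the defects whose supports are at mutual distance at least 3. Let $U_{\mathcal D}$ be the ordered exponential of $K$ over a time interval of length $c_*/2$, with later times on the left, in which each defect's term $A$ is omitted during the last $c/2$ units of time. For $E\subset\Lambda\cap\Gamma$ put
$$J=\exp\Big(\frac t2\sum_{x\in E}G_x\Big)\prod_{\mathcal D}e^{L/2},\qquad U=JU_{\mathcal D},\qquad \Xi(\mathcal D,E)=\operatorname{tr}\big(U\,\Pi e^{(\beta-c_*)K}\,U^*\big).$$
With $\Xi_0=\operatorname{tr}\Pi e^{\beta K}$ we have $\Xi(\emptyset,\Lambda\cap\Gamma)=\Xi_0\,\rho(e^{t\Sigma G})$. On the other hand, $\Xi(\mathcal D,\emptyset)$ is the trace of a product of Lee–Yang operators.

The operator inside the trace is positive semidefinite, and we write $\langle\cdot\rangle$ for the state it defines. Replacing $U$ by $VU$ multiplies $\Xi$ by $\langle V^*V\rangle$. If we add a point $x$ to $E$, then $V=1+\frac t2G_x+O(t^2)$ by (2.2). So $\log\Xi$ increases by
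$$t\langle G_x\rangle+O(t^2). \tag{3.3}$$

Suppose instead that we add a defect $(c,A,L)$ at distance at least 3 from the others. Then $V$ is the product of $Je^{L/2}J^{-1}=e^{L/2}+O(t)$ and an ordered exponential of $-A(s)$, $0\le s\le c/2$. Here
$$A(s)=JU(s)\,A\,U(s)^{-1}J^{-1},$$
and $U(s)$ is the part of $U_{\mathcal D}$ belonging to the last $s$ units of time.

The other defects commute with $A$ and $[K,A]$. Hence $A(0)=A+O(t)$ and $A'(0)=[K,A]+O(t)$. The second derivative is the conjugate of $[K,[K,A]]$ by $JU(s)$. It is bounded by (2.2), which applies with $\theta\le1/8$ when $c_*$ and $t$ are small. Therefore
$$\begin{aligned}V&=e^{L/2}\Big(1-\frac c2A+\frac{c^2}8\big(A^2-[K,A]\big)\Big)+O(c^3)+O(t)\\&=1+\frac F2+\frac{F^2}8-\frac c8[L+cK,A]+O(c^3)+O(t).\end{aligned}$$
The commutator is anti-Hermitian, so it cancels in $V^*V$ to this order. Thus $\log\Xi$ increases by
$$\langle F\rangle+O(\mathrm{cost})+O(t). \tag{3.4}$$

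We now make a Lindeberg replacement. Start with $\mathcal D=\emptyset$ and $E=\Lambda\cap\Gamma$, and visit the points of $E$ in turn. At $x$, remove $x$ from $E$. Then propose at most one defect, choosing the translate by $x$ of the $k$th defect with probability $tq_k$. Accept it unless it is too close to a defect already accepted.

The probability that an earlier defect obstructs any proposal at $x$ is $O(t)$. Apply (3.3) and (3.4) in the state obtained just after the removal of $x$. By (3.1), the expected change of $\log\Xi$ in one step is $O(\varepsilon)t+O(t^2)$. After $N$ steps,
$$\frac1{tN}\,\mathrm E\log\frac{\Xi(\mathcal D,\emptyset)}{\Xi_0}=\frac1{tN}\log\rho(e^{t\Sigma G})+O(\varepsilon)+O(t). \tag{3.5}$$

### 3.3 Analytic Continuation

Let $G$ be as in Section 3.2 and admissible. Let $C\neq0$ be self-adjoint, act on at most two sites, and commute with $\Pi$. Suppose that $1+\kappa C$ is Lee–Yang on a disc $|\kappa-\kappa_0|<\delta$, where $0<\delta\le\kappa_0\le c_*/\|C\|$.

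Write $\kappa=\kappa_0+\delta z$, with $z\in(-1,1)$ at first. To the defects that approximate $G$, adjoin the defect $(\kappa_0\|C\|,\,0,\,\log(1+\kappa C))$ with weight $1/\delta$. The enlarged family satisfies (3.1) for $G+(\kappa_0/\delta+z)C$, with error $\varepsilon+O(\kappa_0^2/\delta)$.

The positions and types of the random defects have a law that does not depend on $z$. For each outcome, $\Xi(z)=\Xi(\mathcal D,\emptyset)$ is a polynomial that is positive at $z=0$. By (LY) it has no zero in $|z|<1$. So the left side of (3.5) extends to an analytic function $f$ on this disc.

Moreover $\Xi(z)=\operatorname{tr}\big(W\prod(1+\kappa C_x)\big)$, where $W\ge0$ does not depend on $z$ and the $C_x$ have disjoint supports. If there are $n$ factors, diagonalizing them together gives
$$|\Xi(z)|\le\Xi(0)(1+2\delta\|C\|)^n.$$
Since $\mathrm E\,n\le tN/\delta$, it follows that
$$\operatorname{Re}f(z)\le f(0)+2\|C\|\qquad(|z|<1). \tag{3.6}$$

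Functions that satisfy (3.6) and have $f(0)$ bounded form a normal family. Pass to subsequential limits as $\Lambda$ grows, then as $t\to0$, and then as $\varepsilon\to0$. By (2.3) and (3.5), *there is an analytic function $f$ on the unit disc that satisfies (3.6) and*
$$f(z)=S\big(G+(\kappa_0/\delta+z)C\big)+O(\kappa_0^2/\delta)\qquad(-1<z<1). \tag{3.7}$$
The constant in the error depends only on $d$, $r$ and $\|C\|$. In particular, it does not depend on $G$.

## 4. Limiting Shape

Regard $R_\Lambda$ in (2.7) as a local operator on $\mathbb Z^d$, and put
$$g_\Lambda(h)=S(hZ_0-R_\Lambda).$$
By (3.2), $-R_\Lambda$ is admissible. Apply (3.7) with $C=2rZ_0$ and $\kappa_0=\delta\to0$. This shows that the $g_\Lambda$ extend analytically to the disc $|h-2r|<2r$. They form a normal family there, since the $R_\Lambda$ are uniformly bounded.

For large $h$ their limit is easy to find. Take a state with $\omega(Z_0)=m$. Then (2.6) and (2.7) give
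$$\liminf g_\Lambda(h)\ge hm-m^2.$$
Conversely, every $\omega\in\mathcal K$ has $\omega(R_\Lambda)\ge\omega(Z_0)^2-O(1/N)$. When $h\ge2r\ge2m$, the function $h\mu-\mu^2$ increases on $\mu\le m$. Hence
$$g_\Lambda(h)\to hm-m^2 \tag{4.1}$$
for $2r\le h<4r$.

By Vitali's theorem, (4.1) holds for all $0<h<4r$. Now every $\omega\in\mathcal K$ satisfies $\omega(R_\Lambda)\ge-g_\Lambda(h)-hr$. Letting $\Lambda$ grow and then $h\downarrow0$, we get
$$\liminf\omega\big((\ell/N)^2\big)\ge m^2.$$
Together with (2.6), this proves (1.1).

### 4.1 The Energy

Let $\mathcal K^+$ be the set of $\omega\in\mathcal K$ with $\omega(Z_0)=m$. We first show that any $\omega\in\mathcal K$ agrees with some member of $\mathcal K^+$ on all the $B_{xy}$.

By averaging, we may assume that $\omega$ is rotation invariant. Give the letters in $\Lambda\cap\Gamma$ the weights $e^{\pm u/N}$, with $u>0$. Let $\omega_u$ be a limit point of the functionals
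$$A\mapsto\frac{\omega(e^{uM/N}\,\Sigma A)}{N\,\omega(e^{uM/N})}.$$
For local $A\ge0$ we have $\omega(e^{uM/N}A_x)=\omega(A_x^{1/2}e^{uM/N}A_x^{1/2})+O(1/N)$. So $\omega_u$ is an invariant state with $\omega_u\le e^{2ur}\omega$. Since $\mathcal K$ is a face, $\omega_u\in\mathcal K$.

By (1.1), the Schur function (2.4) at $h=u/N$ converges in mean square to the constant
$$\varphi(u)=\frac{\sinh um}{um},$$
which we read as 1 if $m=0$. When $A$ is rotation invariant we may replace $e^{uM/N}$ by (2.4), and the Cauchy–Schwarz inequality then gives $\omega_u(A)=\omega(A)$. By convexity in $u$ we also have $\omega_u(Z_0)=\varphi'(u)/\varphi(u)$, which tends to $m$ as $u\to\infty$. Any limit point of the $\omega_u$ is the required member of $\mathcal K^+$.

It remains to show that $\omega(B_{xy})$ is constant on $\mathcal K^+$. Let
$$C=\sum_{i<j}B_{ij}+\sum_iZ_i,$$
summed over the $2r$ slots at $x$ and $y$. On the range of $\Pi$ this equals $B_{xy}+Z_x+Z_y+r(r-1)$. By (2.8) with $c_i=\tau=1$, the operator $1+\kappa C$ is Lee–Yang for
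$$\kappa=\kappa(w)=\frac2{w^2+2r+1},\qquad|\operatorname{Im}w|\le1.$$

Let $n$ be large and put $\kappa_0=\kappa(n)$. For $|\zeta|\le1$ we have $\kappa(n+\zeta)=\kappa_0-4\zeta n^{-3}+O(n^{-4})$. By Rouché's theorem these values cover the disc with center $\kappa_0$ and radius $\delta=n^{-3}$. As $n\to\infty$,
$$q:=\kappa_0/\delta\to\infty,\qquad \kappa_0^2/\delta\to0.$$

Apply (3.7) to $G=-q\,(B_{xy}+r(r-1)+2m)$, which is admissible by (3.2). By (2.1) and the compactness of $\mathcal K$, the resulting functions satisfy
$$f(z)=\max_{\omega\in\mathcal K}\big[2q(\omega(Z_0)-m)+z\,\omega(C)\big]+o(1)\ \longrightarrow\ \max_{\omega\in\mathcal K^+}z\,\omega(C)$$
for real $z$. By (3.6) the limit is analytic. Its two one-sided derivatives at $0$ are the maximum and the minimum of $\omega(C)$ on $\mathcal K^+$, so these are equal. This proves (1.2).

Limits of equilibrium states are equilibrium states, so the common value $\omega(B_{xy})$ is continuous in $\beta$. The one-sided derivatives of the pressure in $\beta$ are the extreme values on $\mathcal K$ of the density of $K$. Hence the pressure is continuously differentiable.

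### 4.2 The Magnetization

Let $\Delta=-1$ and $d\ge3$. The infrared bound [7, 4], which is valid for $-1\le\Delta\le0$, states that
$$0\le\sum_{x\in\Lambda}e^{ik\cdot x}\rho(Z_0Z_x)\le\frac{C_\beta}{|k|^2}$$
for all nonzero momenta $k\in(-\pi,\pi]^d$ of the torus. Here $C_\beta$ is independent of $\Lambda$ and locally bounded in $\beta$.

Let $\sigma_\Lambda^2$ be the expectation in (1.3), and let $E\subset\Lambda$ have $n$ sites. Expand the mean square of $n^{-1}\sum_EZ_x$ in Fourier modes. The zero mode contributes $\sigma_\Lambda^2$. The modes with $0<|k|\le\eta$ contribute $O(\eta^{d-2})$. By Parseval's identity, the others contribute $O(\eta^{-2}/n)$. With $\eta=n^{-1/d}$ this gives
$$\rho\bigg(\Big(\frac1n\sum_{x\in E}Z_x\Big)^2\bigg)=\sigma_\Lambda^2+O(n^{2/d-1}). \tag{4.2}$$

Take a subsequence along which $\sigma_\Lambda^2\to\sigma^2$ and $\rho\to\omega\in\mathcal K$. Let $Q$ be a fixed cube and $E=Q\cap\Gamma$. By rotation invariance, (4.2) becomes
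$$\omega(R_Q)=3\sigma^2+O(n^{2/d-1}).$$
As $Q$ grows, the left side tends to $m^2$ by (1.1). So $3\sigma^2=m^2$ for every such subsequence.

The same formula now exhibits $m(\beta)^2$ as a locally uniform limit of the functions $\beta\mapsto\omega(R_Q)$, which are continuous by Section 4.1. This proves (1.3).

We also obtain the limiting distribution on the torus. Formula (4.2) with $E=\Lambda\cap\Gamma$, together with (2.5), shows that $\ell/N\to m$ in probability under $\rho$. Then (2.4) gives $\rho(e^{uM/N})\to\varphi(u)$. So the sublattice magnetization $M/N$ is asymptotically uniform on $[-m,m]$, as is one component of a uniformly oriented vector of length $m$.

## 5. Planar and Classical Spins

In these models the ergodic theorem takes the place of the Schur functions.

### 5.1 Planar Quantum Spins

Let $|\Delta|<1$. The rotations are now those about the $Y$ axis. Since $\Delta^{|x|}$ is summable,
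$$R_\Lambda=(\Sigma X_0/N)^2+(\Sigma Z_0/N)^2+O(1/N).$$
For ergodic $\omega\in\mathcal K$ let $\mu(\omega)=(\omega(X_0),\omega(Z_0))$. The mean ergodic theorem gives $\omega(R_\Lambda)\to|\mu(\omega)|^2$. Rotating $\omega$ shows that $|\mu(\omega)|\le m$.

An extreme point of $\mathcal K^+$ is ergodic, so it supplies the lower bound that preceded (4.1). The rest of that argument is unchanged, and it gives $|\mu(\omega)|=m$ for every ergodic $\omega\in\mathcal K$.

Each such state is therefore a rotation of a member of $\mathcal K^+$. The proof that $\omega(B_{xy})$ is constant on $\mathcal K^+$ is unchanged. Since $\mathcal K$ is the closed convex hull of its ergodic members, (1.2) follows. For $\Delta\le0$ and $d\ge3$, Section 4.2 gives (1.3) with 2 in place of 3.

### 5.2 Classical Spins

Let the $s_x$ be unit vectors with $\nu=2$ or $3$ components, and let $K=\sum_{\text{edges}}s_x\cdot s_y$. The Gibbs weight is $e^{\beta K}$ with respect to uniform measure. Write $s_x=(X_x,Y_x,Z_x)$, with $Y_x=0$ when $\nu=2$. Put $B_{xy}=s_x\cdot s_y$ and $r=1$. We must supply (LY), (3.7) and (3.2).

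For (LY), take a Lee–Yang operator on any number of slots per site. Expand it in tensor products of Pauli matrices, and replace each Pauli matrix by the corresponding component of the spin at its site. Call the resulting polynomials *Lee–Yang*. They are closed under multiplication, by taking tensor products. They include
$$\Big|\sum c_xs_x+(0,0,\tau)\Big|^2+w^2,\qquad 1+\kappa Z_x,\qquad 1\pm Y_x,$$
under the conditions of Section 2.3. For the last of these the symbol is $(1\pm ia)(1\mp ib)$. For $c\ge0$, the function $e^{cB_{xy}}$ is a uniform limit of Lee–Yang polynomials.

The integral of such a polynomial over the spheres is a positive multiple of the trace of the operator times $\Pi$. This is because the average of the $n$th tensor power of a rank-one projection on $\mathbb C^2$ is $\Pi/(n+1)$. So (LY) and Hurwitz's theorem give the same alternative for integrals of products of these functions. For $\nu=2$, insert the normalized factors $(1-Y_x^2)^k$ and let $k\to\infty$. This passage to classical spins is in the spirit of [6].

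For (3.7), let a defect be a function $F=\log T-cA$ with $\|F\|_\infty\le1$. Here $T$ is a positive Lee–Yang polynomial, $0\le c\le\beta$, and $A$ is a sum of distinct terms of $K$. Its cost is $\|F\|_\infty^2$. In the first term of (3.1) use the seminorm $\sup_{\omega\in\mathcal K}|\omega(\cdot)|$, which bounds the change in $S$.

Run the replacement of Section 3.2 with $G=\sum q_kF_k$ and
$$\Xi(\mathcal D,E)=\int\exp\Big(\beta K+\sum_{\mathcal D}F+t\sum_{x\in E}G_x\Big)\prod ds_x.$$
Now (2.3) follows from the definition of $P$. Both (3.3) and (3.4) are instances of $\log\langle e^F\rangle=\langle F\rangle+O(\|F\|_\infty^2)$. So (3.7) follows as before.

For (3.2), observe as before that constants, all $B_{xy}$, and $-B_{xy}$ for neighbors are admissible. Suppose that $-B$ is admissible, where $B=B_{xy}$. Let $H$ be the sum of the spins adjacent to $x$, and put $A=s_x\cdot H$.

Write $\simeq$ for equality of expectations in all equilibrium states. Given the other spins, $s_x$ has density proportional to $e^{\beta s_x\cdot H}$. If $v$ does not depend on $s_x$, integration by parts on the sphere gives
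$$(s_x\cdot H)(s_x\cdot v)\simeq H\cdot v-\gamma\,s_x\cdot v,\qquad\gamma=(\nu-1)/\beta. \tag{5.1}$$
Take $T=|s_x+\frac c2(H+\eta s_y)|^2$ with $c=\eta^2$. Using (5.1) with $v=H$ and with $v=s_y$, we find
$$\begin{aligned}\log T-cA&=c\eta B+\frac{c^2}4|H+\eta s_y|^2-\frac{c^2}2(A+\eta B)^2+O(\eta^6)\\&\simeq(\eta^3+\gamma\eta^5)B+\frac{\gamma\eta^4}2A-\frac{\eta^4}4|H|^2-\frac{\eta^5}2H\cdot s_y+O(\eta^6).\end{aligned}$$
The cost of this defect is $O(\eta^6)$, and $-B$, $-A$ and $|H|^2$ are admissible. Giving the defect the weight $2\eta^{-5}$ therefore shows that $-H\cdot s_y$ is admissible. Adding back all but one of its terms shows that $-s_{x'}\cdot s_y$ is admissible for each neighbor $x'$ of $x$. Induction gives (3.2).

The argument of Section 5.1 now applies, with the infrared bound of [10]. For $\nu=2,3$, in every dimension and at every temperature, each ergodic Gibbs state has magnetization of length $m(\beta)$, and the pressure is continuously differentiable in $\beta$. For $d\ge3$ the function $m(\beta)$ is continuous, and the limit in (1.3) equals $m(\beta)^2/\nu$.
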